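\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^{n-1}}
\newcommand{\dd}{\,dx}
\title{The Jones--Wolff bound for $p$-harmonic measure\\
on Reifenberg flat boundaries for every $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the dimension of $p$-harmonic measure in $\R^n$, $n\geq3$. For every $p>2$ we prove that the $p$-harmonic measure of a sufficiently flat Reifenberg domain is carried by a set of $\sigma$-finite $(n-1)$-dimensional Hausdorff measure. Lewis, Nystr\"om and Vogel proved this for $p\geq n$, and it is false for $p\leq2$. Our theorem applies to the flat boundary points of an arbitrary open set, and it gives a positive lower density almost everywhere. If a Reifenberg flat boundary stays a fixed relative distance from hyperplanes at all small scales, the Hausdorff and packing dimensions of the measure are strictly less than $n-1$. The proof adds two Rellich fields to the Bochner identity for the gradient magnitude. This bounds the integrals of $|Du|^a$ over level sets for $1<a<p-1$, a range which cannot be extended below $1$.
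\par\medskip\noindent\textbf{Keywords.} $p$-harmonic measure, Hausdorff dimension, Reifenberg flat domain, weighted Hessian, Rellich identity.
\par\noindent\textbf{MSC 2020.} 35J92, 31C45, 28A78.
\end{abstract}

\section{Introduction}

Let $\Omega,O\subset\R^n$ be open, $n\geq3$, and $p>2$. We consider functions $u\in C(O)$ such that
\begin{equation}\label{eq:main}
 u>0\ \text{ and }\ \diver(|Du|^{p-2}Du)=0\ \text{ in }O\cap\Omega,
 \qquad u=0\ \text{ in }O\setminus\Omega .
\end{equation}
Such a function is $p$-subharmonic and belongs to $W^{1,p}_{\rm loc}(O)$. Its \emph{$p$-harmonic measure} is the Radon measure $\mu$ on $O\cap\partial\Omega$ defined by
\[
 \int\varphi\,d\mu=-\int|Du|^{p-2}Du\cdot D\varphi\dd,\qquad\varphi\in C_c^\infty(O);
\]
see \cite[Chapters 7 and 21]{HKM}. We use the abbreviations
\[
 P=p-1,\qquad Q=|Du|,\qquad
 \Theta(y,r)=\frac{\mu(\overline B_r(y))}{r^{n-1}},\qquad
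 A(y,r)=\frac1r\sup_{B_r(y)}u .
\]
For $y\in\partial\Omega$, we call $\Omega$ \emph{$\delta$-flat in $B_r(y)$} if there is a unit vector $\nu$ with
\[
 B_r(y)\cap\{(x-y)\cdot\nu>\delta r\}\subset B_r(y)\cap\Omega
 \subset\{(x-y)\cdot\nu\geq-\delta r\}.
\]
It is \emph{$\delta$-Reifenberg flat} if this holds for all $y\in\partial\Omega$ and all $r$ up to some $r_0>0$. For every $\delta>0$, the boundary of such a set can have dimension greater than $n-1$.

Planar harmonic measure has dimension at most one, by Makarov \cite{Mak} and Jones and Wolff \cite{JW}, and it is carried by a set of $\sigma$-finite length \cite{W93}. For $n\geq3$ the bound $n-1$ fails on the snowflakes of Wolff \cite{W95} and of Lewis, Verchota and Vogel \cite{LVV}, which can be taken arbitrarily flat. Upper bounds between $n-1$ and $n$ go back to Bourgain \cite{Bo}; see Badger and Jain \cite{BJ} for recent ones. The planar theory for $p\ne2$ was developed in \cite{BL,LNP}.

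Lewis, Nystr\"om and Vogel \cite{LNV} studied $p\neq2$ in Reifenberg flat domains of $\R^n$. For $p\geq n$ and small $\delta$, they proved that $\mu$ is carried by a set of $\sigma$-finite $\Hm$ measure, and that its dimension is less than $n-1$ on every sufficiently flat Wolff snowflake. For $1<p<2$ they found flat snowflakes on which the dimension exceeds $n-1$. For $2<p<n$ they found particular snowflakes on which it is less than $n-1$, and the general flat domain was left undecided. Akman, Lewis and Vogel \cite{ALV} extended the $\sigma$-finiteness theorem to all open sets for $p>n$ and to uniformly fat boundaries for $p=n$. We decide the flat case in the remaining range $2<p<n$. Flatness is needed only at the points under consideration.

\begin{theorem}[Jones--Wolff bound at flat points]\label{thm:main}
Let $n\geq3$ and $p>2$. There is $\delta=\delta(n,p)>0$ with the following property. Let $u$ satisfy \eqref{eq:main}, and let $\Gamma$ be the set of $y\in O\cap\partial\Omega$ such that $\Omega$ is $\delta$-flat in $B_r(y)$ for all sufficiently small $r$. Then for $\mu$-almost every $y\in\Gamma$, either
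\begin{equation}\label{eq:dichotomy}
 \lim_{r\to0}\Theta(y,r)=\infty
 \qquad\text{or}\qquad
 0<\liminf_{r\to0}\Theta(y,r)\leq\limsup_{r\to0}\Theta(y,r)<\infty .
\end{equation}
The restriction of $\mu$ to $\Gamma$ is carried by a set of $\sigma$-finite $\Hm$ measure and of packing dimension at most $n-1$. In particular, this holds for $\mu$ itself if $\Omega$ is $\delta$-Reifenberg flat.
\end{theorem}

Together with the examples above, this shows that the bound $n-1$ holds in all sufficiently flat domains if and only if $p>2$.

The condition $p\geq n$ in \cite{LNV,ALV} has an algebraic origin. Put $e=Du/Q$ and $\mathbb E=I+(p-2)e\otimes e$. The expression $\diver(Q^s\mathbb E D\log Q)$ is a quadratic form in $D^2u$, and this form is nonnegative exactly when
\[
 s\geq m=\frac{(p-1)(n-2)}{n-1}.
\]
Those papers need $s=p-2$, and $p-2\geq m$ means $p\geq n$. The same number $m$ limits the interior weighted Hessian estimates of \cite{DPZZ,Sarsa}. Kim \cite[Theorem 1.1]{Kim} lowered the interior threshold by a small positive amount. Near a flat boundary we can reach every $s\in(0,p-2)$. In the next statement $s=a-1$.

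\begin{theorem}[Integral means and weighted Hessian estimate]\label{thm:means}
Let $n\geq3$, $p>2$ and $1<a<p-1$. There are $\delta>0$ and $C$, depending only on $n,p,a$, such that the following holds. Let $\Omega$ be $\delta$-Reifenberg flat, let $u$ satisfy \eqref{eq:main}, and let $y_0\in O\cap\partial\Omega$. For all sufficiently small $R$, with $B=B_R(y_0)$,
\begin{equation}\label{eq:means}
 \sup_{t>0}\int_{B\cap\{u=t\}}Q^a\,d\Hm
 +\int_{B\cap\Omega}u\,Q^{a-3}|D^2u|^2\dd
 \leq CR^{n-1}A(y_0,R)^a .
\end{equation}
\end{theorem}

For $s<m$, the square of the derivative of $Q$ in the direction $e$ has a negative coefficient in the quadratic form. We compensate for it by Rellich identities \cite{Rellich} for $\log Q$ and for the components of $e$, with the gradient direction as multiplier. Up to a divergence and a cubic error, they allow normal energy to be exchanged for tangential energy. The form that remains is definite, with the sign of $(a-1)(p-1-a)$. Flatness makes the cubic error small. The role of the sign of $p-2$ was already visible in the perturbation of a half-space computed in \cite{LNV}.

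The Hessian term in \eqref{eq:means} also gives a strict inequality. We call $\partial\Omega$ \emph{$\beta$-nonflat}, where $0<\beta<1$, if for all $y\in\partial\Omega$, all $r\leq r_0$ and every hyperplane $\Pi$, some point of $\partial\Omega\cap B_r(y)$ is at distance more than $\beta r$ from $\Pi$. No self-similarity is required.

\begin{theorem}[Dimension drop]\label{thm:drop}
Let $n\geq3$ and $p>2$. There is $\delta=\delta(n,p)>0$, and for each $\beta$ there is $\gamma_*=\gamma_*(n,p,\beta)>0$, such that the following holds. If $\Omega$ is $\delta$-Reifenberg flat, $\partial\Omega$ is $\beta$-nonflat, and $u$ satisfies \eqref{eq:main}, then
\[
 \lim_{r\to0}\frac{\mu(\overline B_r(y))}{r^{n-1-\gamma_*}}=\infty
 \qquad\text{for $\mu$-almost every }y .
\]
Hence $\mu$ is carried by a set of Hausdorff and packing dimension at most $n-1-\gamma_*$.
\end{theorem}

Subsection \ref{sec:sharp} shows that \eqref{eq:means} fails on such boundaries when $0<a<1$. We make no assertion about the part of $\mu$ outside $\Gamma$.

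\section{Preliminaries and geometric estimates}

\subsection{Standard estimates and notation}

We use the comparison principle, Harnack's inequality and the Caccioppoli inequality for nonnegative subsolutions \cite{HKM}. With H\"older's inequality, the last one gives
\begin{equation}\label{eq:cacc}
 \int_{B_r(y)}Q^a\dd\leq Cr^nA(y,2r)^a
 \qquad(0<a\leq p,\ B_{2r}(y)\Subset O).
\end{equation}
We also use the interior $C^{1,\alpha}$ estimate for $p$-harmonic functions \cite{DiB,Tol}, and Schauder estimates where the gradient does not vanish.

One boundary result is needed. Lewis and Nystr\"om \cite{LN} proved a scale-invariant H\"older estimate, up to the boundary of a Lipschitz domain, for the logarithm of the ratio of two positive $p$-harmonic functions vanishing there. Apply it in a half-space, with one of the functions equal to $x_n$, and let the scale tend to infinity. This gives:
\begin{equation}\label{eq:liouville}
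 \parbox{0.82\textwidth}{\emph{a positive $p$-harmonic function in $\{x_n>0\}$ which vanishes continuously on $\{x_n=0\}$ is a multiple of $x_n$.}}
\end{equation}

At points of $O\cap\Omega$ with $Q>0$, put $\ell=\log Q$ and write, in the splitting $\R e\oplus e^\perp$,
\[
 \frac{D^2u}{Q}=\begin{pmatrix}h&g^T\\ g&S\end{pmatrix},\qquad
 \kappa=\frac{|D^2u|}{Q},\qquad \lambda=\frac uQ .
\]
Thus $\kappa^2=h^2+2|g|^2+|S|^2$. The equation reads $\mathbb E:D^2u=0$, and
\begin{equation}\label{eq:frame}
 D\ell=he+g,\qquad \partial_je_i=S_{ij}+g_ie_j,\qquad
 \diver e=\tr S=-Ph,\qquad D\lambda=e-\lambda D\ell .
\end{equation}
In particular $|D\ell|\leq\kappa$ and $|De|\leq\kappa$. Finally, $d(x)=\dist(x,\R^n\setminus\Omega)$.

\subsection{Approximation by half-space solutions}

For Reifenberg flat domains, estimates of the following kind belong to the boundary theory used in \cite{LNV}. We give a proof, because here flatness is assumed only at the points of a compact set.

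\begin{lemma}[Half-space approximation]\label{lem:approx}
For $0<\varepsilon\leq1/100$ there is $\delta=\delta(n,p,\varepsilon)\in(0,1/100]$ with the following property. Let $F\subset O\cap\partial\Omega$ be compact, and let $\Omega$ be $\delta$-flat in $B_r(y)$ for all $y\in F$ and $r\leq r_0$. Then there is $r_1>0$ such that, for all $y\in F$ and $r\leq r_1$, we have $B_{40r}(y)\Subset O$, and for some unit vector $\nu=\nu(y,r)$ the function
\[
 v(z)=\frac{u(y+rz)}{rA(y,r)}
\]
satisfies:
\begin{enumerate}
\item[(i)] in $B_{40}$, $v>0$ where $z\cdot\nu>\varepsilon$, $v=0$ where $z\cdot\nu<-\varepsilon$, and $|v-(z\cdot\nu)_+|\leq\varepsilon$;
\item[(ii)] the $C^3$ norm of $v-z\cdot\nu$ on $B_{20}\cap\{z\cdot\nu>1/100\}$ is at most $\varepsilon$;
\item[(iii)] $C_n^{-1}A(y,r)^P\leq\Theta(y,r)\leq C_nA(y,r)^P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decrease $r_0$ so that the closed $r_0$-neighborhood of $F$ lies in $O$. Fix $y\in F$ and write $M(r)=\sup_{B_r(y)}u$.

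\emph{Step 1: a lower bound.} Let $\nu_r$ be a normal for the flatness condition in $B_r(y)$, and put $x_r=y+r\nu_r/2$. The ball $B_{r/5}(x_{r/2})$ lies in $\Omega\cap B_r(y)$, so $(x_{r/2}-y)\cdot\nu_r\geq r/6$. Thus the $r/10$-neighborhood of the segment $[x_{r/2},x_r]$ lies in $O\cap\Omega$. Harnack's inequality gives $u(x_{r/2})\geq2^{1-N}u(x_r)$ with some $N=N(n,p)\geq2$. As $y$ varies in $F$, the points $x_{r_0}$ stay in a compact subset of $O\cap\Omega$. Hence
\begin{equation}\label{eq:lower}
 M(r)\geq c\,r^{N-1}\qquad(r\leq r_0),
\end{equation}
where $c>0$ may depend on $u$ and $F$, but not on $y$.

\emph{Step 2: scales of controlled growth.} We claim that (i)--(iii) hold if $\delta$ and $r/r_0$ are small in terms of $n,p,\varepsilon$ and
\begin{equation}\label{eq:growth}
 M(\rho)\leq(4\rho/r)^NM(r)\qquad(r\leq\rho\leq r_0).
\end{equation}
Consider any sequence of such configurations with $\delta_j\to0$ and $L_j=r_0/r\to\infty$, and let $v_j$ be the rescaled functions. Use flatness at the rescaled radius $R_j=\min\{L_j,\delta_j^{-1/2}\}$, and rotate its normal to $e_n$. Put $\tau_j=\delta_j^{1/2}$. In $B_{R_j}$, the function $v_j$ is positive and $p$-harmonic on $\{z_n>\tau_j\}$, and it vanishes on $\{z_n\leq-\tau_j\}$. Moreover $\sup_{B_1}v_j=1$, and $v_j\leq(4R)^N$ on $B_R$ for $1\leq R\leq R_j$.

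For a point $z^0$ with $z^0_n=-\tau_j$, compare the subsolution $v_j$ on $\{1<|z-z^0+e_n|<2\}$ with a radial $p$-harmonic function vanishing on the inner sphere. We obtain $v_j\leq C_R(z_n+\tau_j)_+$ on $B_R$ for large $j$. By this bound and the interior estimates, a subsequence converges locally uniformly in $\R^n$. The limit is nonnegative, vanishes on $\{z_n\leq0\}$, is $p$-harmonic on $\{z_n>0\}$, and has supremum one on $B_1$. By Harnack's inequality and \eqref{eq:liouville}, it equals $(z_n)_+$.

On compact subsets of $\{z_n>0\}$ the convergence holds in $C^1$, and then in $C^3$ by Schauder estimates. The gradients converge almost everywhere and are locally bounded in $L^p$ by \eqref{eq:cacc}. Hence $|Dv_j|^{p-2}Dv_j$ converges in $L^1_{\rm loc}$, and the measures of the $v_j$ converge weakly to $\Hm$ restricted to $\{z_n=0\}$. Their masses on $\overline B_1$ are the ratios $\Theta/A^P$. So (i)--(iii) hold for large $j$ along the subsequence, and the claim follows.

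\emph{Step 3: all small scales.} Put $\rho_k=2^{-k}r_0$ and $G_k=M(\rho_k)/\rho_k^N$. Call $k$ a record if $G_k\geq G_j$ for all $j\leq k$. If $k\geq1$ is a record, then \eqref{eq:growth} holds for $\rho_k\leq r\leq2\rho_k$. Choose $k_0$ so that Step 2 applies when $r\leq2\rho_{k_0}$. By \eqref{eq:lower}, $G_k\to\infty$ uniformly in $y$. Hence there is a record in an interval $[k_0,k_1]$ that does not depend on $y$. If $k\geq k_0$ is a record, (i) gives $G_{k+1}\geq2^N(\frac12-\varepsilon)G_k\geq G_k$, so $k+1$ is a record too. We take $r_1=\rho_{k_1}$, decreased if necessary so that $40r_1\leq r_0$.
\end{proof}

From now on $\varepsilon$ is small and $F,r_1$ are as in the lemma. By (i),
\begin{equation}\label{eq:doubling}
 \left|\frac{A(y,tr)}{A(y,r)}-1\right|\leq\frac\varepsilon t
 \qquad(y\in F,\ r\leq r_1,\ 0<t\leq40),
\end{equation}
and $|d(x)-(x-y)\cdot\nu|\leq2\varepsilon r$ for $x\in\Omega\cap B_{20r}(y)$. Let
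\[
 W(y,r)=B_{20r}(y)\cap\{(x-y)\cdot\nu(y,r)>r/100\}.
\]
On this set (ii) yields
\begin{equation}\label{eq:whitney}
 \left|\frac Q{A(y,r)}-1\right|+|e-\nu|+\left|\frac\lambda d-1\right|+\lambda\kappa\leq C\varepsilon,
 \qquad \operatorname{Lip}\kappa\leq Cr^{-2}.
\end{equation}
We shall work in the open set
\begin{equation}\label{eq:U}
 U=\bigl\{x\in\Omega:\ \dist(x,F)<\min\{10\,d(x),r_1\}\bigr\}.
\end{equation}
If $x\in U$ and $\hat x$ is a nearest point of $F$, then $x\in W(\hat x,|x-\hat x|)$. Consequently $u$ is smooth in $U$, and
\begin{equation}\label{eq:onU}
 Q>0,\qquad |\lambda/d-1|+\lambda\kappa+|D\lambda-e|\leq C\varepsilon\qquad\text{in }U .
\end{equation}

\section{Proof of the density and integral estimates}

\subsection{A corrected Bochner identity}

For a smooth function $v$ define the Rellich field
\[
 \mathcal R[v]=(e\cdot Dv)\,\mathbb EDv-\tfrac12(\mathbb EDv\cdot Dv)\,e,
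\]
and put
\[
 V_0=\mathbb ED\ell=g+Phe,\qquad V_1=\mathcal R[\ell],\qquad V_2=\sum_{i=1}^n\mathcal R[e_i],
\]
where the $e_i$ are the Cartesian components of $e$. For $0<a<P$ let $s=a-1$, $\theta=1-a/P$, and
\begin{equation}\label{eq:X}
 X=Q^a\left\{e+\theta\lambda V_0
 +\theta\lambda^2\left[\Bigl(P-\frac{2s}3\Bigr)V_1+\Bigl(1-\frac s{3P}\Bigr)V_2\right]\right\}.
\end{equation}

\begin{lemma}[Corrected identity]\label{lem:identity}
At the points of $O\cap\Omega$ where $Q>0$,
\begin{equation}\label{eq:identity}
 \diver X=\theta\,Q^a\lambda\left[\frac s3\Bigl(\frac{|S|^2}P+4|g|^2+Ph^2\Bigr)+\mathcal E\right],
 \qquad|\mathcal E|\leq C(n,p)\,\lambda\kappa^3 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:frame},
\begin{equation}\label{eq:d0}
 \diver(Q^ae)=(a-P)Q^ah=-\theta PQ^ah .
\end{equation}
Since $V_0=(e\cdot D)e-(\diver e)e$, we have
\[
 \diver V_0=\sum_{i,j}\partial_ie_j\,\partial_je_i-(\diver e)^2=|S|^2-P^2h^2 .
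\]
This is the usual Bochner identity; compare \cite[Lemma 3.1]{Kim}, whose notation for the blocks of the Hessian we follow. As $D(Q^a\lambda)=Q^a(e+s\lambda D\ell)$, it follows that
\begin{equation}\label{eq:d1}
 \diver(Q^a\lambda V_0)=PQ^ah+Q^a\lambda\bigl(|S|^2+s|g|^2+P(s-P)h^2\bigr).
\end{equation}

In the divergence of $\mathcal R[v]$, the two terms $D^2v(e,\mathbb EDv)$ cancel. Every derivative of $e$ or $\mathbb E$ is $O(\kappa)$, so
\[
 \diver\mathcal R[v]=(e\cdot Dv)\,\mathbb E:D^2v+O(\kappa|Dv|^2).
\]
Take $v=\Phi(Du)$, where $\Phi(\xi)$ is $\log|\xi|$ or $\xi_i/|\xi|$. Then $|Dv|\leq\kappa$ and
\[
 \mathbb E:D^2v=\sum_k\Phi_k\,\mathbb E:D^2u_k+\sum_{k,l}\Phi_{kl}\,\mathbb EDu_k\cdot Du_l .
\]
Differentiating the equation gives $\mathbb E:D^2u_k=-(\partial_k\mathbb E):D^2u=O(Q\kappa^2)$. Also $\Phi_k=O(Q^{-1})$ and $\Phi_{kl}=O(Q^{-2})$. Therefore $\mathbb E:D^2v=O(\kappa^2)$, and
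\[
 |V_j|\leq C\kappa^2,\qquad|\diver V_j|\leq C\kappa^3\qquad(j=1,2).
\]
Next, $2\mathcal R[v]\cdot e=P(e\cdot Dv)^2-|Dv-(e\cdot Dv)e|^2$. By \eqref{eq:frame} this gives
\[
 2V_1\cdot e=Ph^2-|g|^2,\qquad 2V_2\cdot e=P|g|^2-|S|^2 .
\]
Since $D(Q^a\lambda^2)=2Q^a\lambda e+O(Q^a\lambda^2\kappa)$, we obtain
\begin{align}
 \diver(Q^a\lambda^2V_1)&=Q^a\lambda\bigl(Ph^2-|g|^2+O(\lambda\kappa^3)\bigr),\label{eq:d2}\\
 \diver(Q^a\lambda^2V_2)&=Q^a\lambda\bigl(P|g|^2-|S|^2+O(\lambda\kappa^3)\bigr).\label{eq:d3}
\end{align}
Add \eqref{eq:d0}--\eqref{eq:d3} with the coefficients in \eqref{eq:X}. The terms linear in $h$ cancel. After division by $\theta Q^a\lambda$, the coefficients of $|S|^2$, $|g|^2$ and $Ph^2$ are, in this order,
\[
 1-\Bigl(1-\frac s{3P}\Bigr)=\frac s{3P},\qquad
 s-\Bigl(P-\frac{2s}3\Bigr)+\Bigl(P-\frac s3\Bigr)=\frac{4s}3,\qquad
 s-P+\Bigl(P-\frac{2s}3\Bigr)=\frac s3 .\qedhere
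\]
\end{proof}

Given $a\in(0,P)$ with $a\ne1$, we now fix $\varepsilon=\varepsilon(n,p,a)$ small and take the corresponding $\delta$ from Lemma \ref{lem:approx}. By \eqref{eq:onU} and \eqref{eq:identity}, we may assume that the quantities $C\varepsilon$ in \eqref{eq:whitney} and \eqref{eq:onU} are at most $1/1000$, and that
\begin{equation}\label{eq:sign}
 |X-Q^ae|\leq\tfrac1{10}Q^a,\qquad
 \operatorname{sgn}(a-1)\diver X\geq c\,Q^a\lambda\kappa^2\qquad\text{in }U,
\end{equation}
with $c=c(n,p,a)>0$. Below, $\eta$ denotes a smooth cutoff with $0\leq\eta\leq1$, equal to one on $B_{2R}(y_0)$, supported in $B_{3R}(y_0)$, and with $|D\eta|\leq2/R$. For $y_0\in F$ and $R\leq r_1/4$, \eqref{eq:cacc} and \eqref{eq:doubling} give
\begin{equation}\label{eq:cutoff}
 \int_U|X||D\eta|\dd\leq CR^{n-1}A(y_0,R)^a .
\end{equation}

\subsection{A packing inequality}

\begin{proposition}[Packing estimate]\label{prop:packing}
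Let $1<a<P$, $y_0\in F$ and $R\leq r_1/4$. Let $B_{\rho_i}(y_i)$, $i\geq1$, be pairwise disjoint balls with $y_i\in F\cap\overline B_R(y_0)$ and $\rho_i\leq R$. Then
\begin{equation}\label{eq:packing}
 \sum_{i\geq1}\frac{\mu(\overline B_{\rho_i}(y_i))}{\Theta(y_i,\rho_i)^\theta}
 \leq C(n,p,a)\,\frac{\mu(\overline B_R(y_0))}{\Theta(y_0,R)^\theta}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that the family is finite. Put $t_i=\rho_i/5$, $t_*=\min_it_i$, and
\[
 \rho(x)=\max\Bigl\{t_*,\ \dist(x,F),\ \max_i\bigl(t_i-|x-y_i|\bigr)\Bigr\}.
\]
This function is positive and $1$-Lipschitz. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[3/8,\infty)$. Define $\varphi=\chi(\lambda/\rho)$ in $U$.

Where $\eta\varphi\ne0$, we have $\max\{t_*,\dist(x,F)\}\leq4\lambda\leq5d$ and $\dist(x,F)\leq3r_1/4$. By \eqref{eq:U}, the function $\eta\varphi$ is therefore Lipschitz with compact support in $U$. Almost everywhere on the set where $\chi'(\lambda/\rho)\neq0$, the vector $D\varphi$ is a positive multiple of
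\[
 D\lambda-\frac\lambda\rho D\rho=e+\xi,\qquad|\xi|\leq\tfrac12 .
\]
The first inequality in \eqref{eq:sign} then gives $X\cdot D\varphi\geq\frac15Q^a|D\varphi|$. We multiply $\diver X\geq0$ by $\eta\varphi$, integrate by parts, and use \eqref{eq:cutoff}:
\begin{equation}\label{eq:stopped}
 \int_U\eta\,Q^a|D\varphi|\dd\leq CR^{n-1}A(y_0,R)^a .
\end{equation}

Let $\nu_i=\nu(y_i,t_i)$, and consider the cylinders
\[
 Z_i=\bigl\{y_i+z+t\nu_i:\ z\perp\nu_i,\ |z|\leq t_i/100,\ t_i/8\leq t\leq4t_i\bigr\}.
\]
We have $Z_i\subset U\cap W(y_i,t_i)\cap B_{\rho_i}(y_i)$. In particular the $Z_i$ are disjoint, and $\eta=1$ on them. On the face $t=t_i/8$ we have $\rho\geq4t_i/5$ and $\lambda\leq t_i/6$, so $\varphi=0$. On the face $t=4t_i$ the numbers $t_j-|x-y_j|$ are all negative, so $\rho\leq5t_i$, while $\lambda\geq3t_i$. Thus $\varphi=1$ there. Integration along the segments parallel to $\nu_i$, together with \eqref{eq:whitney} and \eqref{eq:doubling}, gives
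\[
 \int_{Z_i}Q^a|D\varphi|\dd\geq c\,\rho_i^{n-1}A(y_i,\rho_i)^a .
\]
Sum over $i$ and use \eqref{eq:stopped}. Since $a=P(1-\theta)$, Lemma \ref{lem:approx}(iii) turns the result into \eqref{eq:packing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a=p/2$, which lies in $(1,P)$ because $p>2$. For fixed $r_0$, the set of $y\in\partial\Omega$ at which $\Omega$ is $\delta$-flat for all $r\leq r_0$ is closed. Hence $\Gamma$ is a countable union of compact sets $F$ as in Lemma \ref{lem:approx}, and it suffices to treat one of them.

For $K>0$ let $F_K=\{y\in F:\liminf_{r\to0}\Theta(y,r)<K\}$. Let $y_0\in F$ and $R\leq r_1/4$. By the Vitali theorem for Radon measures \cite[Theorem 2.8]{Mat}, $\mu$-almost all of $F_K\cap\overline B_R(y_0)$ is covered by disjoint closed balls centred in this set, of radius at most $R$, for which $\Theta<K$. Proposition \ref{prop:packing} gives
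\begin{equation}\label{eq:weak}
 \mu\bigl(F_K\cap\overline B_R(y_0)\bigr)\leq C\left(\frac K{\Theta(y_0,R)}\right)^\theta\mu(\overline B_R(y_0)).
\end{equation}
Letting $K\to0$ shows that the lower density is positive $\mu$-almost everywhere on $F$.

Next let $F_K'$ be the set of points of $F_K$ with infinite upper density. Given $L$, cover $\mu$-almost all of $F_K'$ by disjoint closed balls centred in $F_K'$, of radius at most $r_1/4$, for which $\Theta>L$. These balls lie in a fixed compact subset of $O$. Summing \eqref{eq:weak} over them and letting $L\to\infty$ gives $\mu(F_K')=0$. This proves \eqref{eq:dichotomy}.

Finally, $\mu$-almost all of $F$ is covered by the sets
\[
 \{y\in F:\ \Theta(y,r)\geq1/k\text{ for all }r\leq r_1/k\},\qquad k\in\mathbb N .
\]
For small $r$, each of them contains the centres of at most $C_kr^{1-n}$ disjoint closed balls of radius $r$. It therefore has finite $\Hm$ measure and upper Minkowski dimension at most $n-1$.
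\end{proof}

\subsection{Integral means on level sets}\label{sec:local}

In the rest of the paper $\Omega$ is $\delta$-Reifenberg flat and $y_0\in O\cap\partial\Omega$. We apply Lemma \ref{lem:approx} to the intersection $F$ of $\partial\Omega$ with a small closed ball about $y_0$. For $x\in\Omega$ near $y_0$ we have $\dist(x,F)=d(x)$, so $x\in U$. All points below are taken sufficiently close to $y_0$, and all radii sufficiently small. Volume integrals are taken over subsets of $\Omega$.

For each $L\geq1$ we have
\begin{equation}\label{eq:compare}
 C_L^{-1}A(y,r)\leq Q(x)\leq C_LA(y,r)
 \qquad(y\in\partial\Omega,\ |x-y|\leq Lr,\ d(x)\geq r/L).
\end{equation}
Indeed, $Q(x)$ is comparable to $A(\hat x,d(x))$ by \eqref{eq:whitney}. Each of the balls $B_{d(x)}(\hat x)$ and $B_r(y)$ lies in a bounded dilate of the other, so \eqref{eq:doubling} applies.

\begin{proof}[Proof of Theorem \ref{thm:means}]
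Near $y_0$ the level sets $\{u=t\}$, $t>0$, are smooth with unit normal $e$. The divergence theorem gives
\begin{equation}\label{eq:level}
 \int_{\{u=t\}}\eta\,X\cdot e\,d\Hm+\int_{\{u>t\}}\eta\diver X\dd=-\int_{\{u>t\}}X\cdot D\eta\dd .
\end{equation}
Now use \eqref{eq:sign}, \eqref{eq:cutoff} and $Q^a\lambda\kappa^2=uQ^{a-3}|D^2u|^2$, and let $t\downarrow0$ in the volume term.
\end{proof}

\section{Uniformly nonflat boundaries}

We keep the conventions of Subsection \ref{sec:local} and assume in addition that $\partial\Omega$ is $\beta$-nonflat. We bound the Hessian energy from below near every point, sum these bounds, and absorb an error term. An interior argument with the same three steps is used in \cite[Sections 2 and 3]{Kim}.

\subsection{A lower bound for the Hessian energy}

Put $\sigma=\beta/100$ and
\[
 T(x)=\{x'\in\Omega:\ |x'-x|\leq7d(x),\ d(x')\geq\sigma d(x)/4\}.
\]

\begin{lemma}[Nondegeneracy]\label{lem:charge}
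There is $c=c(n,p,\beta)>0$ such that $\int_{T(x)}\kappa^2\,dx'\geq c\,d(x)^{n-2}$.
\end{lemma}

\begin{proof}
After a translation and a dilation, $\hat x=0$ and $d(x)=1$. Put $\tau=\sigma^2/150$. We claim that there is $x_*\in\Omega\cap\overline B_5$ with $\lambda(x_*)\geq\sigma$ and $\lambda(x_*)\kappa(x_*)>\tau$.

Suppose there is none. Let $x_0=5\nu(0,1)$, $e_0=e(x_0)$, and $L(z)=\lambda(x_0)+e_0\cdot(z-x_0)$. Take $z\in B_3$ with $L(z)\geq2\sigma$, and move along the segment from $x_0$ to $z$. As long as we are in $\Omega$ and $\lambda\geq\sigma$, \eqref{eq:frame} gives $|De|\leq\tau/\sigma$ and $|D\lambda-e|\leq\tau$. The segment has length at most $8$, so on this part of it
\[
 |D\lambda-e_0|\leq9\tau/\sigma,\qquad|\lambda-L|\leq72\tau/\sigma\leq\sigma/2 .
\]
Hence $\lambda\geq3\sigma/2$ and $d\geq\sigma$ there, and by continuity these bounds hold on the whole segment. We draw two conclusions. First, $L<2\sigma$ on $\partial\Omega\cap B_3$. Second, $d\leq5\sigma$ on $B_3\cap\{L=2\sigma\}$, so every point of $B_2\cap\{L=0\}$ is within $7\sigma$ of $\partial\Omega$.

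By nonflatness and the first conclusion, there is $y'\in\partial\Omega\cap B_1$ with $L(y')=-b$ and $b>100\sigma$. Lemma \ref{lem:approx}(i) and \eqref{eq:whitney} give $b\leq1/10$. Let $\nu'$ be a normal for the flatness condition in $B_{4b}(y')$. If $\omega\perp e_0$ and $|\omega|\leq1$, the point $y'+b(e_0+\omega)$ lies in $B_2\cap\{L=0\}$. By the second conclusion it is within $7\sigma$ of $\partial\Omega\cap B_{4b}(y')$. Therefore
\[
 |(e_0+\omega)\cdot\nu'|\leq4\delta+7\sigma/b\leq\tfrac15
\]
for all such $\omega$. This is impossible for a unit vector $\nu'$, and the claim is proved.

We have $\sigma/2\leq d(x_*)\leq5$ and $\kappa(x_*)\geq\tau/10$. By \eqref{eq:whitney}, the Lipschitz constant of $\kappa$ on $B_{\sigma/4}(x_*)\subset T(x)$ is at most $C\sigma^{-2}$. So $\kappa\geq\tau/20$ on a ball about $x_*$ whose radius depends only on $n,p,\beta$.
\end{proof}

\begin{lemma}[Weighted covering estimate]\label{lem:cover}
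Let $0<a<P$, $0\leq\gamma\leq1$, $t>0$, and $w=(\lambda+t)^{-\gamma}$. Then
\begin{equation}\label{eq:cover}
 \int\eta w\frac{Q^a}\lambda\dd\leq C\int\eta w\,Q^a\lambda\kappa^2\dd+\frac CR\int_{B_{24R}(y_0)}w\,Q^a\dd,
 \qquad C=C(n,p,\beta).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\Omega\cap B_{3R}(y_0)$, so that $T(x)\subset B_{24R}(y_0)$. By \eqref{eq:onU} and \eqref{eq:compare}, the values of $d$, $\lambda$, $Q$ and $w$ on $T(x)$ are comparable to their values at $x$. Also $\eta(x)\leq\eta(x')+C\lambda(x')/R$ for $x'\in T(x)$. Lemma \ref{lem:charge} thus gives
\[
 \Bigl(\eta w\frac{Q^a}\lambda\Bigr)(x)\leq\frac C{d(x)^n}\int_{T(x)}\Bigl(\eta+\frac\lambda R\Bigr)w\,Q^a\lambda\kappa^2\,dx' .
\]
For fixed $x'$, the integral of $d(x)^{-n}$ over $\{x:x'\in T(x)\}$ is at most $C$. Integrate in $x$, and use $\lambda\kappa\leq1$ in the term containing $\lambda/R$.
\end{proof}

\subsection{Absorption and the dimension drop}

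\begin{proof}[Proof of Theorem \ref{thm:drop}]
Take $a=p/2$. By Theorem \ref{thm:means} and \eqref{eq:cover} with $\gamma=0$, the function $Q^a/\lambda$ is integrable near $y_0$. Decrease $R$ so that it is integrable on $B_{24R}(y_0)$ and $\lambda\leq1$ there.

Let $w$ be as in Lemma \ref{lem:cover}, and let $\chi$ be as in the proof of Proposition \ref{prop:packing}. Multiply the second inequality in \eqref{eq:sign} by $\eta w\chi(\lambda/t')$ and integrate by parts. The term containing $\chi'$ has a favorable sign, because $X\cdot D\lambda\geq0$. Also $|Dw|\leq2\gamma w/\lambda$. Letting $t'\downarrow0$, we find
\[
 \int\eta w\,Q^a\lambda\kappa^2\dd\leq C\gamma\int\eta w\frac{Q^a}\lambda\dd+\frac CR\int_{B_{3R}(y_0)}w\,Q^a\dd .
\]
All these integrals are finite, since $w$ is bounded. Insert this inequality in \eqref{eq:cover}, and fix $\gamma=\gamma(n,p,\beta)>0$ so small that the first term on the right is absorbed. The remaining integrals are bounded independently of $t$, because $w\leq1/\lambda$. Letting $t\downarrow0$ gives
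\begin{equation}\label{eq:gain}
 \int_{B_{2R}(y_0)}Q^ad^{-1-\gamma}\dd<\infty .
\end{equation}

For $y\in\partial\Omega$ let $Y(y,r)=\{x\in B_{2r}(y):d(x)>r/3\}$. This set has volume at least $cr^n$. By \eqref{eq:compare} and Lemma \ref{lem:approx}(iii),
\[
 \Theta(y,r)^{-\theta}\leq Cr^{-n}\int_{Y(y,r)}Q^{a-P}\dd .
\]
If $x\in Y(y,r)$, then $d(x)/2<r<3d(x)$ and $y\in B_{7d(x)}(\hat x)$. The $\mu$-measure of this ball is at most $CQ(x)^Pd(x)^{n-1}$. Fubini's theorem and \eqref{eq:gain} now give
\[
 \int_{B_R(y_0)}\int_0^{R/2}\Theta(y,r)^{-\theta}r^{-\gamma}\,\frac{dr}r\,d\mu(y)
 \leq C\int_{B_{2R}(y_0)}Q^ad^{-1-\gamma}\dd<\infty .
\]
So the inner integral is finite for $\mu$-almost every $y\in B_R(y_0)$. By \eqref{eq:doubling}, $\Theta(y,r)^{-\theta}r^{-\gamma}$ changes by a bounded factor on each interval $[r,2r]$. It must therefore tend to zero as $r\to0$. This is the asserted limit, with $\gamma_*=\gamma/\theta$. Countably many balls $B_R(y_0)$ cover $O\cap\partial\Omega$, and the dimension bound follows by counting disjoint balls as in the proof of Theorem \ref{thm:main}.
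\end{proof}

\subsection{The obstruction below the exponent one}\label{sec:sharp}

For every $\delta>0$ there are $\delta$-Reifenberg flat domains with uniformly nonflat boundary. An example is the product of $\R^{n-2}$ with a planar domain bounded by a von Koch curve of small angle. The next proposition therefore shows that Theorem \ref{thm:means} does not extend to any $a\in(0,1)$.

\begin{proposition}[Unbounded integral means]
Let $p>2$, $0<a<1$ and $\delta\leq\delta(n,p,a)$. Under the assumptions of this section, for every ball $B\Subset O$ centred at $y_0$,
\[
 \limsup_{t\downarrow0}\int_{B\cap\{u=t\}}Q^a\,d\Hm=\infty .
\]
\end{proposition}

\begin{proof}
Suppose that the upper limit is finite. Now \eqref{eq:sign} reads $\diver X\leq-cQ^a\lambda\kappa^2$. By \eqref{eq:level}, $Q^a\lambda\kappa^2$ is integrable near $y_0$. By Lemma \ref{lem:cover}, so is $Q^a/\lambda$. Fix $R$ so that the latter is integrable on $B_{3R}(y_0)$, and put $I(t)=\int_{\{u=t\}}\eta Q^a\,d\Hm$. The coarea formula gives
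\[
 \int_0^\infty I(t)\frac{dt}t=\int\eta\frac{Q^a}\lambda\dd<\infty,
\]
so $I(t_j)\to0$ along some sequence $t_j\downarrow0$. Subtract \eqref{eq:level} at $t_j$ from \eqref{eq:level} at $t$, and let $j\to\infty$. With constants independent of $t$, we obtain
\begin{equation}\label{eq:small}
 I(t)\leq C\int_{B_{3R}(y_0)\cap\{0<u<t\}}Q^a\dd\leq C\sup_{B_{3R}(y_0)\cap\{0<u<t\}}\lambda .
\end{equation}

Iterating \eqref{eq:doubling} over dyadic scales gives $c\,d^{1/10}\leq Q\leq Cd^{-1/10}$. Since $u=\lambda Q$, the right side of \eqref{eq:small} is at most $Ct^{10/11}$, and $Q\geq ct^{1/9}$ on $\{u=t\}$. By Lemma \ref{lem:approx}(i), for small $t$ the projection of $\{u=t\}\cap B_{2R}(y_0)$ along $\nu(y_0,R)$ contains a disc of radius $R$. Hence $I(t)\geq ct^{a/9}$, which contradicts \eqref{eq:small} as $t\downarrow0$.
\end{proof}

\section*{Further remarks}

Lemma \ref{lem:identity} holds in every domain at noncritical points. Flatness is what makes $\lambda\kappa$ small, so that the quadratic term dominates. As $p\downarrow2$ the interval $1<a<p-1$ shrinks to a point and this term disappears, in agreement with Wolff's examples. The constant $\delta(n,p)$ comes from a compactness argument and is not evaluated here. We do not treat the endpoint $a=1$, and we do not determine for which $p\in(2,n)$ the bound $n-1$ holds in all domains.

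\end{document}
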